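\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{corollaria}[theorema]{Corollary}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\LL{\mathbb{L}}
\def\C{\mathcal{C}}
\def\K{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cB{\mathcal{B}}
\def\G{\Gamma}
\def\g{\gamma}
\def\e{\varepsilon}
\def\lab{\mathfrak{l}}

\begin{document}

\title{Ergodicity of Generic $C^2$ Coin Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{coin billiard} of M.~Bialy describes the geodesic flow on the surface of a right cylinder of height $\ell$ over a convex table. For $\ell=0$ it is the classical billiard. Bialy asked whether the coin map can be ergodic. We prove that, for every $\ell\ge 0$, the coin map and all of its powers are ergodic for a dense $G_\delta$ set of $C^2$ tables of positive curvature. In particular, there are ergodic classical billiards with $C^2$ boundary of positive curvature, arbitrarily $C^2$-close to a circle. The proof shows that a random perturbation of a smooth table, made on many scales at once, has no almost invariant set of intermediate measure.
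\end{abstract}

\section{Introduction}

By a \emph{table} we mean a compact convex domain $\G\subset\R^2$ whose boundary is a $C^2$ curve of positive curvature. The \emph{coin} $\C(\G,\ell)$ is the surface of the solid $\G\times[0,\ell]$. A typical geodesic of this surface crosses the top face along a chord, runs down the side, crosses the bottom face, and climbs back up. Each time it passes over an edge, it keeps its angle with that edge. Bialy proposed this system as a variant of the billiard \cite{bialy}.

Let $s$ be arclength on $\partial\G$, and let $\theta$ be the angle with the tangent. One chord followed by one passage along the side gives the \emph{coin map}
\[
T=T_2\circ T_1,\qquad T_2(s,\theta)=(s+\ell\cot\theta,\theta),
\]
of the annulus $\A=\partial\G\times(0,\pi)$, where $T_1$ is the billiard map of $\G$. It preserves the probability measure $\mu$ proportional to $\sin\theta\,ds\,d\theta$. We allow $\ell=0$, in which case $T=T_1$. Bialy raised three questions.

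\begin{question}\label{q1}
Does $T$ have invariant curves, in particular near $\partial\A$?
\end{question}

\begin{question}\label{q2}
For which tables is $T$ integrable?
\end{question}

\begin{question}\label{q3}
Is there a coin for which $T$ is ergodic?
\end{question}

Barbieri and Clarke \cite{bc} made progress on the first two. They found KAM curves for analytic coins that are thin or nearly circular. They showed that tall noncircular $C^5$ coins have horseshoes and no essential invariant curves near $\partial\A$. They also proved that, among $C^5$ tables, only the disc gives a foliation of $\A$ by essential invariant curves. For Question \ref{q3} their results give obstructions only, since a KAM curve rules out ergodicity.

\subsection*{Main Results}

We identify a table with its support function $h$. The set of tables is then the open subset $\K=\{h+h''>0\}$ of $C^2(\T)$, where $\T=\R/2\pi\Z$, so it is a Baire space.

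\begin{theorema}\label{thm_a}
For every $\ell\ge0$ there is a dense $G_\delta$ subset of $\K$ consisting of tables for which $T^q$ is ergodic for all $q\ge1$.
\end{theorema}

There is no restriction on the height or on the shape. Height zero is already of interest.

\begin{corollaria}\label{cor_b}
The classical billiard in a generic $C^2$ table of positive curvature is ergodic. In particular, every ellipse is a $C^2$ limit of ergodic tables.
\end{corollaria}

The first return of a geodesic to the top face is described by $T^2$, which leads to the following statement.

\begin{corollaria}\label{cor_c}
For a generic $\G\in\K$, the heights $\ell>0$ for which the geodesic flow on $\C(\G,\ell)$ is ergodic form a $G_\delta$ set that contains every positive rational number.
\end{corollaria}

The main difficulty is that a table is a function of one variable, whereas $\A$ has two dimensions. Changing a short arc of $\partial\G$ changes $T$ on a whole strip of $\A$. The local perturbations used in the theory of $C^1$-generic conservative diffeomorphisms \cite{acw,bonatti} are therefore unavailable. Instead, we add to a smooth table independent random bumps on many scales, with one scale $\delta$ stronger than the rest. The argument has four parts.

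\begin{enumerate}[(I)]
\item An orbit meets new randomness until it returns close to a boundary point it has already visited. We show that, over a time polynomial in $\log(1/\delta)$, two successive returns to within $\delta$ have probability at most $\delta^{2-o(1)}$.
\item Between returns the curvatures are independent, so the orbit is hyperbolic. It follows that an almost invariant set is determined, up to measure $\delta^{2-o(1)}$, by $\delta^{-2-o(1)}$ bits. Given these bits, one can tell whether a point is in the set from its past alone, and also from its future alone.
\item At a scale finer than $\delta^2$, the table has more independent bumps than there are bits. Each bump shifts the future against the past. The two readings can then agree only if the set has a small boundary. Such a set needs fewer bits, and a second application shows that it is nearly empty or nearly everything.
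\item The bumps at the finest scale act on a typical orbit like independent noise. This turns the absence of almost invariant sets into equidistribution.
\end{enumerate}

Several ingredients are classical. Baire category proofs of ergodicity go back to Oxtoby and Ulam \cite{ou}, and to Kerckhoff, Masur and Smillie for polygonal billiards \cite{kms}. The hyperbolicity in (II) is Furstenberg's phenomenon \cite{furstenberg}, which we obtain by the methods of Kunz and Souillard \cite{ks} and Wegner \cite{wegner}. We exploit it through a finite-time form of Hopf's argument \cite{hopf}. A related product estimate across hyperbolic orbit segments appears in recent work on the standard map \cite{openai,slijepcevic}. Lyapunov exponents under noise that is renewed at each step were studied in \cite{bxy}, and recurrence under a fixed random perturbation was studied in \cite{kh}.

\subsection*{Bialy's Questions and Comparison with Classical Billiards}

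\begin{enumerate}
\item \textbf{Invariant Curves and Integrability:} An ergodic coin map has no essential invariant curve, no island, and no nonconstant measurable first integral. Thus the KAM curves of \cite{bc} all disappear under suitable perturbations that are arbitrarily small in $C^2$.

\item \textbf{Ergodicity:} Theorem \ref{thm_a} answers Question \ref{q3} affirmatively for $C^2$ tables, at every height. In \cite{bc} the question is posed for $C^\infty$ boundaries. We do not obtain such examples, and that version remains open for tall coins. A theorem covering every height must restrict the regularity, since thin analytic coins are not ergodic.

\item \textbf{Classical Billiards:} Lazutkin's caustics prevent ergodicity in smooth tables \cite{lazutkin}, and Douady showed that $C^6$ is enough for this \cite{douady}. Bunimovich's stadium is ergodic, but its curvature is discontinuous \cite{bunimovich}. The question of how smooth a chaotic convex table can be dates from these results. Bunimovich and Grigo recount its history in \cite{bg}, where they find elliptic orbits in $C^2$ smoothings of the stadium. Fan and Hasselblatt recently proved ergodicity of certain strictly convex tables with two corners \cite{fh}. To our knowledge, Corollary \ref{cor_b} gives the first ergodic convex billiards with $C^2$ boundary.
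\end{enumerate}

\subsection*{Structure of the Paper}

Section \ref{sec_coin} fixes notation and collects formulas for the coin map. Section \ref{sec_random} introduces the random tables. Parts (I) to (IV) occupy Sections \ref{sec_rec} to \ref{sec_erg}, and the last of these contains the proofs of the results above. The appendix provides two estimates on random tridiagonal matrices.

\section{The Coin Mapping}\label{sec_coin}

Here we describe orbits in a way that lets us compare different tables. Constants in this section depend only on $\ell$ and on upper and lower bounds for the curvature.

\subsection{Collisions and Flights}

Let $H$ be a primitive of the support function $h$. The boundary point with outer normal $e^{i\psi}$, its arclength coordinate and its radius of curvature are
\begin{equation}\label{eq_jets}
\g=(H'+iH'')e^{i\psi},\qquad s=H+H'',\qquad \rho=H'+H'''.
\end{equation}
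We refer to a boundary point by $\psi$ or by $s$, and write $|s-s'|$ for distance along $\partial\G$.

An orbit is a sequence of \emph{collisions} $z_j=(s_j,\theta_j)$, $j\in\Z$, joined by \emph{flights}. If $\ell=0$ every flight is a chord, and $z_j=T^jz_0$. If $\ell>0$, chords alternate with \emph{side flights}, and $z_{2j}=T^jz_0$. Each step $z_j\mapsto z_{j+1}$ preserves $\mu$, and so does reversal of time. We identify a chord with its initial collision, and also with its oriented line. Then $\mu$ is proportional to the usual measure on lines. A side flight is specified by its initial $s$ and its angle $\theta$.

By \eqref{eq_jets}, an orbit segment is also an orbit segment of any table of the same perimeter for which $H$ has the same $2$-jets at the collisions.

We use the following standard facts about a chord of length $\cL$ from $z_0$ to $z_1$. The numbers $\cL$, $|s_1-s_0|$, $\sin\theta_0$ and $\sin\theta_1$ are comparable. The changes of coordinates between $(s_0,\theta_0)$, $(s_1,\theta_1)$ and $(s_0,s_1)$ have bounded derivatives. Finally,
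\begin{equation}\label{eq_line}
\text{a boundary point within $d$ of its line is within $Cd/\cL$ of $s_0$ or $s_1$.}
\end{equation}
For flights of either kind, the law of $(s_j,s_{j+1})$ under $\mu$ has bounded density on $\partial\G\times\partial\G$.

For $i\in\{0,1\}$, the chords with a given value of $s_i$ form a \emph{pencil}, parametrised by $\theta_i$. Let $R^i_\alpha$ be the shift $\theta_i\mapsto\theta_i+\alpha$ along these pencils. One can go from $(s_0,s_1)$ to $(s_0',s_1')$ through $(s_0,s_1')$. Hence there is a constant $C_1$ such that, for any function $u$ of the chord,
\begin{equation}\label{eq_osc}
\frac1{r^2}\int_E\int_{|z'-z|\le r}|u(z')-u(z)|\,dz'dz\le\frac Cr\sum_{i=0,1}\int_{-C_1r}^{C_1r}\int_{E'}|u\circ R^i_\alpha-u|\,dz\,d\alpha .
\end{equation}
Here $dz=ds\,d\theta$, the set $E'$ is the $C_1r$-neighbourhood of $E$, and $r$ is small compared with the distance from $E$ to $\partial\A$.

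\subsection{Generating Function}

The length $\cL(s_j,s_{j+1})$ of a flight is $|\g(s_{j+1})-\g(s_j)|$ for a chord. For a side flight it is $\sqrt{\ell^2+(s_{j+1}-s_j)^2}$, with $s$ lifted to $\R$. In both cases $\partial_1\cL=-\cos\theta_j$ and $\partial_2\cL=\cos\theta_{j+1}$. So orbit segments are the critical points of total length with fixed ends.

The Hessian $\cH$ of total length is tridiagonal. Its off-diagonal entry $\beta_j=\partial_1\partial_2\cL(s_j,s_{j+1})$ equals $\sin\theta_j\sin\theta_{j+1}/\cL$ for a chord, and $-\sin^3\theta_j/\ell$ for a side flight. Each flight adjacent to $z_j$ contributes to the $j$-th diagonal entry the amount
\begin{equation}\label{eq_diag}
\frac{\sin^2\theta_j}{\cL}-\frac{\sin\theta_j}{\rho(s_j)}\quad\text{(chord)},\qquad\frac{\sin^3\theta_j}{\ell}\quad\text{(side flight)}.
\end{equation}
For an interval $U$ of indices, let $\cH_U$ be the corresponding block and $G_U=\cH_U^{-1}$. By Cramer's rule, for $i\le j$,
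\begin{equation}\label{eq_cramer}
|G_{(a,b)}(i,j)|=\left|\beta_i\cdots\beta_{j-1}\,\frac{\det\cH_{(a,i)}\det\cH_{(j,b)}}{\det\cH_{(a,b)}}\right|.
\end{equation}
If $\cH_{(a,b)}$ is invertible, nearby orbit segments on $[a,b]$ are parametrised by $(s_a,s_b)$. In this parametrisation we define
\begin{align*}
J&=\left|\frac{\partial\cos\theta_a}{\partial s_b}\right|=|\beta_a\beta_{b-1}G_{(a,b)}(a+1,b-1)|,\\
p^+&=\frac{\partial\cos\theta_a}{\partial s_a}=-\partial_1^2\cL(s_a,s_{a+1})+\beta_a^2\,G_{(a,b)}(a+1,a+1),\\
p^-&=\frac{\partial\cos\theta_b}{\partial s_b}=\partial_2^2\cL(s_{b-1},s_b)-\beta_{b-1}^2\,G_{(a,b)}(b-1,b-1).
\end{align*}
Thus $\mu$ is proportional to $J\,ds_a\,ds_b$. Suppose the segment is cut at interior indices $j_1,\dots,j_k$ into parts with Jacobians $J_0,\dots,J_k$. Jacobi's identity for complementary minors gives
\begin{equation}\label{eq_prod}
J=\left|\det\big(G_{(a,b)}(j_x,j_y)\big)_{x,y=1}^k\right|\,J_0\cdots J_k .
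\end{equation}
For a single cut at $j$ we also have
\begin{equation}\label{eq_schur}
1/G_{(a,b)}(j,j)=p^-_{[a,j]}-p^+_{[j,b]} .
\end{equation}

\section{Construction of Random Tables}\label{sec_random}

Fix $\ell\ge0$, an integer $q\ge1$, and a $C^\infty$ table with support function $h_0=H_0'$. After rescaling table and height together, its perimeter is $2\pi$. From now on, constants $c,C>0$ may depend on these data and may change from line to line, also when they occur in exponents.

A \emph{level} is a number $t=2\pi\,2^{-i}$ with $i\ge2$. Our small parameter is a level $\delta$. Put
\[
\lambda=\log(1/\delta),\qquad K=\lambda^{100},
\]
and let $\sigma$ be the level nearest to $e^{-\lambda^4}$. Only levels $t\ge\sigma$ will be used. The \emph{cells} of level $t$ are the intervals $I=(\psi_I-2t,\psi_I+2t)\subset\T$ with $\psi_I\in t\Z$. Their \emph{cores} $[\psi_I-t/2,\psi_I+t/2)$ tile $\T$.

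Choose a smooth function $\chi$ that is supported in $(-2,2)$ and equals $1$ on $[-1,1]$. To the cells of all levels we attach independent vectors $\xi_I\in\R^4$, each a standard Gaussian conditioned on $|\xi_I|\le\lambda^3$. The random table is defined by
\begin{equation}\label{eq_table}
H(\psi)=H_0(\psi)+\sum_{t\ge\sigma}\ \sum_{I\text{ of level }t}\epsilon_t\,t^3\,\chi(y_I)\sum_{k=0}^3\xi_{I,k}\,y_I^k,\qquad y_I=\frac{\psi-\psi_I}{t},
\end{equation}
where $\epsilon_\delta=\lambda^{-4}$ and $\epsilon_t=K^{-20}$ for $t\ne\delta$. It is smooth and has perimeter $2\pi$. Since there are $O(\lambda^4)$ levels,
\begin{equation}\label{eq_size}
\begin{gathered}
\|h-h_0\|_{C^2}\le C/\lambda,\qquad\|h-h_0\|_{C^1}\le K^{-19},\\
|\rho(s)-\rho(s')|\le K^{-19}\quad\text{if }|s-s'|\le K^{-20}\delta .
\end{gathered}
\end{equation}
The vector $\xi_I$ affects only the arc $\{\psi\in I\}$, and it does not affect the coordinate $s$ outside this arc. Fix $C_0$ such that the arc of a cell of level $t$ is always shorter than $C_0t$.

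We call $\xi_I$ \emph{moderate} if $|\xi_I|\le\lambda^3-1$. The event $\Omega$ that all the vectors are moderate satisfies $\PP(\Omega^c)\le\sigma$. For events involving an orbit, $\PP$ and $\E$ include the choice of $z_0$ according to $\mu$. \emph{With high probability} means with probability tending to $1$ as $\delta\to0$.

Our first lemma keeps orbits away from $\partial\A$. For a fixed integer $k\ge1$, put
\[
\A_k=\{\sin\theta\ge1/(k\lambda^{16})\}.
\]

\begin{lemma}\label{lem_glance}
If $z_j\in\A_k$ and $|j'-j|\le C\lambda^{15}$, then $z_{j'}\in\A_{k+1}$ when $\delta$ is small.
\end{lemma}

\begin{proof}
Consider a chord with small angles $\theta,\theta'$, parallel to the tangent at $\psi$. Then $\int_{-\theta}^{\theta'}\rho(\psi+x)\sin x\,dx=0$. Writing $g=h-h_0$, we have $(g+g'')\sin x=(g'\sin x-g\cos x)'$. It follows that
\[
|\cos\theta-\cos\theta'|\le C(\theta^3+\theta\|g\|_{C^1}).
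\]
By \eqref{eq_size}, $|\theta'-\theta|\le C\theta^2$ as long as $\theta\ge1/K$. Angles near $\pi$ are symmetric. So $1/\sin\theta$ changes by at most $C$ per flight.
\end{proof}

The second lemma lets us turn the tangent at a boundary point without moving the point.

\begin{lemma}\label{lem_tilt}
Let $I$ be a cell of level $t$, fix all the vectors other than $\xi_I$, and let $|\alpha|\le K^{-21}t$. Consider the pairs $(\xi_I,s)$ for which $\xi_I$ is moderate and $s$ lies in the core of $I$. On these pairs there is a map $(\xi_I,s)\mapsto(\xi_I',s)$ that keeps the point $\g(s)$ and turns the tangent there by $\alpha$. It pushes $\PP\times ds$ forward to a measure bounded by $C\,\PP\times ds$.
\end{lemma}

We call this map the \emph{tilt} by $\alpha$ at level $t$.

\begin{proof}
Let $\psi$ be the normal angle at $s$, and put
\[
F(x)=\int_\psi^x(1-\cos(x-y))\rho(y)\,dy .
\]
Then $F'+F'''=\rho$, and $F$ has zero $2$-jet at $\psi$. So the expressions for $\g$ and $s$ in \eqref{eq_jets}, applied to $H-F$, are constant and equal to $\g(s)$ and $s$. Let $Q$ be the quadratic Taylor polynomial of $F$ at $\psi+\alpha$, and replace $H$ by $H-\chi(y_I)Q$. The new table has normal angle $\psi+\alpha$ at the given point.

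This replacement adds to $\xi_I$ a vector $\Delta$ with $|\Delta|\le C|\alpha|/(\epsilon_tt)\le C/K$. For fixed $\psi$, the vector $\Delta$ is an affine function of $\xi_I$, with linear part of norm at most $C|\alpha|/t$. Therefore $(\xi_I,\psi)\mapsto(\xi_I+\Delta,\psi+\alpha)$ is injective and has Jacobian $1+o(1)$. It changes the Gaussian density, and the density $\rho=ds/d\psi$, by bounded factors.
\end{proof}

\section{Recurrence Estimates}\label{sec_rec}

In this section we bound the probability that an orbit comes back close to an earlier collision point. We need the bound for two very different lengths of time, so we introduce parameters $L\ge K$ and $d_*$ with $\sigma\le d_*\le L^{-2}$.

A collision is \emph{admissible} if $\sin\theta\ge1/L$ and every cell containing it has a moderate vector. An orbit segment is admissible if its interior collisions are. For $a<b$, we denote by $(a,b;d)$ the \emph{coincidence} $|s_a-s_b|\le d$. A \emph{pattern} consists of two coincidences $(a,b;d)$ and $(a',b';d')$ with
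\[
a\le a',\qquad b\le b',\qquad(a,b)\ne(a',b'),
\]
together with admissibility of the segment $[a,b']$. Its \emph{length} is $b'-a$. Strictly nested pairs are left out because an orbit that retraces itself produces them at no extra cost.

\begin{theorem}\label{thm_rec}
Let $\Xi=\exp\big(C(\log L)^{3/2}(\log 1/d_*)^{1/2}\big)$ and $d,d'\ge d_*$. A pattern of length at most $L$ has probability at most $\Xi\,dd'$. A single coincidence $(a,b;d)$ on an admissible segment of length at most $L$ has probability at most $\Xi\,d$.
\end{theorem}

All scales below are at least $d_*$, and sums over scales are dyadic. Such sums, and sums over indices, cost a factor $L^C$. In particular, if $\PP(X\le d)\le Ad$ for all $d\ge d_*$ and $X\le\pi$, then $\E\min(1,d/X)\le LAd$.

\subsection{Conditional Estimates}

Consider a segment starting at index $0$, and put $d_j=\min_{0\le i<j}|s_j-s_i|$. Let $\mathcal F_j$ be generated by $s_0,\dots,s_j$ and by the angles and admissibility of $z_1,\dots,z_{j-1}$. An interval of indices is \emph{$r$-separated} if its points $s_i$ are pairwise more than $r$ apart.

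We use Lemma \ref{lem_tilt} in the following way. Tilt the table at an admissible collision $z_j$, at a level $t\le L^{-2}$, keeping the incoming flight. This changes $\theta_j$ by at most $|\alpha|$, so it distorts the joint law of table and orbit by a bounded factor. The old outgoing flight differs from the new one by the angle $\alpha$, or $2\alpha$ if $\ell=0$.

Let $F,F'\ge0$ be functions of the table and of two flights meeting at a boundary point. Suppose that $F$ is bounded by the value of $F'$ on the same flights for every such tilted table. Averaging over $\alpha$ gives
\begin{equation}\label{eq_avg}
\E\,[F;\ z_j\text{ admissible}]\le\frac{L^C}{t}\,\E\int F'\,d\theta' .
\end{equation}
On the right, the outgoing flight runs over all angles with $\sin\theta'\ge1/(2L)$. The image of $d\theta'$ under $\theta'\mapsto s_{j+1}$ is at most $L^Cds_{j+1}$.

\begin{lemma}\label{lem_forward}
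Let $1\le j<m\le L$. Then:
\begin{enumerate}[(i)]
\item $\PP(z_j\text{ admissible},\ d_{j+1}\le d\mid\mathcal F_j)\le L^Cd/d_j$.
\item Let $E$ be the event that $z_j,\dots,z_{m-1}$ are admissible and that $[j,m]$ splits into at most four $r$-separated intervals. Then
\[
\PP(E,\ d_m\le d\mid\mathcal F_j)\le L^Cd/\min(d_j,r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $d\le L^{-3}d_j$. Tilt at $z_j$, at the largest level $t\le\min(L^{-2},d_j/(2C_0))$. This preserves the data generating $\mathcal F_j$. It also preserves the property that a given outgoing flight lands within $d$ of $s_i$. For $i<j$, the reason is that the flight lands outside the tilted arc. For $i=j$, the flight must be a side flight, and its landing point does not depend on the table. Now apply \eqref{eq_avg}.

(ii) Estimates of this form can be composed, and (i) takes us from one interval to the next. So we may assume that $[j,m]$ is $r$-separated and $m\ge j+3$. Put $D=\min(d_j,r)$, and split according to the dyadic number $e$ with $e\le\min(d_{j+1},D)<2e$. By (i), the values $e\le Cd$ have total probability at most $L^Cd/D$, and each larger value has probability at most $L^Ce/D$.

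If $d_{m-1}>e$, a second use of (i) gives the bound $L^C(e/D)(d/e)$.

Suppose that $d_{m-1}\le e$. By separation, $s_{m-1}$ and $s_m$ lie within $e$ and $d$, respectively, of the set $\{s_0,\dots,s_{j-1}\}$. For any table, the collisions $z_{j+1}$ whose orbits do this form a set $Z$ with $\mu(Z)\le L^Ced$, by invariance of $\mu$.

No other collision in $[0,m]$ is closer than $e$ to $s_{j+1}$, or closer than $D$ to $s_j$. We include these conditions in $F$. Apply \eqref{eq_avg} at $z_{j+1}$, at the largest level $t\le\min(L^{-2},e/C_0)$. At the cost of $L^C/e$, the event is replaced by the measure of the set of directions at $s_{j+1}$ that lead to it. This measure is unchanged by tilts at $z_j$ with $C_0t\le D$. So a second application of \eqref{eq_avg} integrates it over $s_{j+1}$, at the cost of $L^C/D$. The result is at most $L^C\mu(Z)/(eD)\le L^Cd/D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_rec}}

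Let $\Xi_n(x)\ge1$ be the least constant such that every pattern of length at most $n$ with $dd'\ge x$ has probability at most $\Xi_n(x)dd'$. Then $\Xi_n(1)=1$, and we must bound $\Xi_n=\Xi_n(d_*^2)$. The claim about single coincidences will follow: $(a,a+1;d)$ has probability at most $Cd$, and any other $(a,b;d)$ forms a pattern with the trivial coincidence $(a+1,b;\pi)$.

A pattern of length $2$ contains a chord of length at least $c/L$, so $\max(d,d')\ge c/L$. Lemma \ref{lem_forward}(i) then gives $\Xi_2\le L^C$.

Now let $n\ge3$ and $n'=\lfloor n/2\rfloor+1$. Consider an admissible segment of length at most $n$, and call its subsegments of length at most $n'$ \emph{windows}. Let $r_*$ be the least $r$ such that some window contains coincidences $(a,b;r)$ and $(a',b';r)$ with $b\le a'$. If there is no such $r\le1$, put $r_*=1$.

For $r<r_*$, the open intervals $(a,b)$ of the $r$-coincidences in a window meet pairwise, so they have a common point. Hence each window splits into two $r$-separated intervals, and the whole segment splits into four.

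\medskip
\emph{Step 1.} We claim that, for $r\le 1$,
\begin{equation}\label{eq_restart}
\PP(r_*\le r,\text{ and the segment contains a $d$-coincidence})\le L^C\Xi_{n'}\,r\,d .
\end{equation}
If $r\le d$ this holds because $\PP(r_*\le r)\le L^C\Xi_{n'}r^2$. By dyadic decomposition, it remains to treat $r/2<r_*\le r$.

Let $W$ be the span of two coincidences realising $r_*$, or a single flight if $r_*=1$. A coincidence in $W$ forms a pattern with at least one of those two. So the probability that $W$ is such a span and contains a $d$-coincidence is at most $L^C\Xi_{n'}rd$, for every $d$.

Extend $W$ to the right end of the segment. If $X$ is the least distance between collision points of $W$, Lemma \ref{lem_forward}(ii) bounds the conditional probability of a $d$-coincidence in the extension by $L^C\min(1,d/X)$. So the bound $L^C\Xi_{n'}rd$ persists, again for every $d$. Extending to the left, with time reversed, proves \eqref{eq_restart}.

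\medskip
\emph{Step 2.} After reversing time if necessary, a pattern has the form $(0,b;d')$, $(a,m;d)$ with $b<m\le n$. Let $\Lambda\ge2$. We claim that its probability is at most
\begin{equation}\label{eq_peel}
L^C\big(\Lambda\Xi_{n'}+\Xi_n(\Lambda dd')\big)dd'+L^C\sum_{i\le b}\ \sum_{D\ge d}\frac dD\,\PP\big((0,b;d'),(i,b+1;D)\big).
\end{equation}
The case $r_*\le\Lambda d$ is covered by \eqref{eq_restart}. Otherwise Lemma \ref{lem_forward}(ii) applies with $r=\Lambda d$.

Suppose that $d_j>\Lambda d$ for some $j\in(b,m)$, and take the last such $j$. Use part (ii) of the lemma from $j+1$ to $m$, and part (i) from $j$ to $j+1$. The conditional probability of $d_m\le d$ given $\mathcal F_j$ is then at most $L^Cd/d_j$. The coincidence realising $d_j$ forms a pattern with $(0,b;d')$, in which the product of the scales exceeds $\Lambda dd'$. This gives the term $\Xi_n(\Lambda dd')$.

If there is no such $j$, use part (ii) from $b+1$ to $m$. This gives the last sum in \eqref{eq_peel}.

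\medskip
\emph{Step 3.} Call a pattern a \emph{triple} if it involves only three indices $0<b<m$. By reversing time we may assume $b\le m/2$. By the triangle inequality, a triple implies a pattern whose first coincidence joins $0$ to $b$ and whose product of scales is $2dd'$. The patterns in the last sum of \eqref{eq_peel} then have length at most $n'$. So triples are bounded by the first term of \eqref{eq_peel} alone.

It remains to reduce a pattern $(0,b;d')$, $(i,b+1;D)$ to triples. It is already a triple if $i=0$ or $i=b$, so assume $0<i<b$. Let $e$ be the distance from $s_b$ to $\{s_1,\dots,s_{b-1}\}$. If $e\le L^3D$, then $(0,b;d')$ and the coincidence realising $e$ form a triple.

Otherwise, tilt at $z_b$ as in the proof of Lemma \ref{lem_forward}(i), with $e$ in place of $d_j$. The collisions $z_1,\dots,z_{b-1}$ do not change. The point $s_0$ moves only if it lies in the tilted arc and the first flight is a chord. The line of that chord does not change, so \eqref{eq_line} shows that $|s_0-s_b|\le L^Cd'$ after the tilt. By \eqref{eq_avg}, the probability is at most
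\[
L^C\sum_{0<i'<b}\ \sum_{e\ge D}\frac De\,\PP\big((0,b;L^Cd'),(i',b;e)\big),
\]
and these patterns are triples.

\medskip
\emph{Step 4.} Steps 2 and 3 give $\Xi_n(x)\le L^C\big(\Lambda\Xi_{n'}+\Xi_n(\Lambda x)\big)$. Choose
\[
\log\Lambda=\big(\log L\,\log(1/d_*)\big)^{1/2}
\]
and iterate from $x=d_*^2$ until $x\ge1$. We obtain $\Xi_n\le\Lambda^C\Xi_{n'}$. The theorem follows after $O(\log L)$ halvings of the length.\qed

\section{Hyperbolicity and Colourings}\label{sec_hyp}

We now show that an almost invariant set is nearly determined by a finite amount of data. Put $\sigma'=K^{-21}\sigma$. A set $A$ of chords, with indicator function $u$, is \emph{almost invariant} if $\mu(A\triangle T^{-q}A)\le\delta^{10}$ and, for $i=0,1$,
\begin{equation}\label{eq_ai}
\frac1{\sigma'}\int_{-\sigma'}^{\sigma'}\int_{\sin\theta\ge\lambda^{-18}}|u\circ R^i_\alpha-u|\,d\mu\,d\alpha\le\delta^{10}.
\end{equation}
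We refer to the values $0$ and $1$ as \emph{colours}.

Let $n$ be the least multiple of $4q$ above $\lambda^{13}$, and let $R=\lceil\lambda\rceil$. A \emph{piece} is an orbit segment of $n$ flights that starts with a chord. A \emph{stretch} consists of $R+1$ consecutive pieces, and the $R$ collisions where they meet are its \emph{junctions}. Put
\[
N=n+20R(R+1)n\le C\lambda^{15}.
\]
The \emph{forward stretches} of a chord $z_0$ are the $20R$ stretches that tile $[n,N]$. Its \emph{backward stretches} tile $[-N,-n]$.

A segment is \emph{regular} if $\sin\theta\ge\lambda^{-17}$ at all of its collisions and, for every interval $U$ of interior indices,
\begin{equation}\label{eq_reg}
\|G_U\|\le K,\qquad|G_U(i,j)|\le\sigma^2\quad\text{when }|i-j|\ge n/3 .
\end{equation}

\subsection{Regular Segments}

\begin{lemma}\label{lem_regular}
Fix $k$. The probability that $\Omega$ holds, that $z_0\in\A_k$, and that no forward stretch is regular is at most $\delta^{2-o(1)}$. The same is true for backward stretches.
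\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_glance}, and Theorem \ref{thm_rec} with $L=K$ and $d_*=\delta^3$. Outside an event of probability $\delta^{2-o(1)}$, one of the two halves of $[n,N]$ is $C_0\delta$-separated, admissible, and satisfies $\sin\theta\ge\lambda^{-17}$. We show that such a half contains a regular stretch, except with probability $2^{-10R}\le\delta^6$.

For each interior collision $z_j$ of the half, let $\psi_j$ be its normal angle, and let $I_j$ be the cell of level $\delta$ whose core contains $\psi_j$. Add $x_j\chi(y_{I_j})(\psi-\psi_j)^3/6$ to $H$. This keeps the orbit segment, increases $\rho(s_j)$ by $x_j$, and leaves the curvature at the other collisions unchanged. It moves $\xi_{I_j}$ along a line, at speed comparable to $1/\epsilon_\delta$.

These operations commute. In the coordinates of $z_j$, the law of table and orbit is proportional to $\PP\times\rho\,d\psi_j\,\sin\theta_j\,d\theta_j$. So the $j$-th operation multiplies the density by a factor that depends only on the $j$-th line. Condition on everything that the operations preserve. The vectors $\xi_{I_j}$ are then independent, and each has density on its line proportional to $\rho(s_j)$ times the truncated Gaussian. Each line contains a moderate vector. Hence the curvatures $1/\rho(s_j)$ are independent, with densities at most $C\lambda^4$.

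Divide the $j$-th row and column of $\cH$ by $\sqrt{\sin\theta_j}$, and write $\tilde G_U$ for the resulting inverses. The off-diagonal entries are now fixed and bounded by $C$. By \eqref{eq_diag}, the diagonal entries are independent with densities at most $C\lambda^4$. A stretch contains $O(\lambda^{28})$ intervals, each of length $O(\lambda^{14})$. By Lemma \ref{lem_jacobi} in the appendix, the following holds with probability at least $1/2$. Every interval satisfies $\|\tilde G_U\|\le\lambda^{47}$, and for every interval of length at least $n/4$ the corner entry of $\tilde G_U$ is at most $\sigma^3$.

Formula \eqref{eq_cramer} shows that
\[
|G_{(a,b)}(i,j)|=\big|G_{(a,b)}(i,i)\,\beta_i\,G_{(i,j)}(i+1,j-1)\,\beta_{j-1}\,G_{(i,b)}(j,j)\big| ,
\]
so \eqref{eq_reg} follows. The $10R$ stretches of the half have disjoint interiors, so these events are conditionally independent.
\end{proof}

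The rest of this section is deterministic. The distance between two configurations is $\max_j|s_j-s_j'|$, and the \emph{tube} of a segment is the ball of radius $K^{-20}\delta$ around it.

\begin{lemma}\label{lem_tube}
Consider a regular segment with at most $K$ flights, and let $r\le K^{-22}\delta$. For any two end values within $r$ of its own, its tube contains exactly one orbit segment with those ends. That segment lies within $K^2r$ of the given one. On these segments $J$ and $|p^\pm|$ are at most $CK$, the Jacobian $J$ varies by a factor at most $2$, and $p^\pm$ varies by at most $K^{-2}$. If the given segment is a piece, the middle collision varies by at most $C\sigma^2$.
\end{lemma}

\begin{proof}
By \eqref{eq_diag} and \eqref{eq_size}, the entries of $\cH$ vary by $O(K^{-19})$ on the tube. Since $\|G\|\le K$, the contraction principle gives existence, uniqueness and the bound on the distance. On the tube, each $G_U$ varies by $O(K^{-17})$ in norm, and each $\det\cH_U$ varies by a factor $1+O(K^{-17})$. Also $1/K\le|\beta_j|\le C$. By \eqref{eq_cramer}, each entry of $G_U$ varies by a factor $1+O(K^{-17})$. The remaining claims follow, the last one from the second condition in \eqref{eq_reg}.
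\end{proof}

\subsection{Colourings}

Divide $\A$ into a grid of squares of side $w$, where $w$ is comparable to $K^{-30}\delta$. Divide $\R$ into intervals of length $1/(10K)$. The \emph{label} of a junction of a regular stretch records three things: the square containing the junction, the interval containing $p^-$ of the incoming piece, and the interval containing $p^+$ of the outgoing piece. There are at most $K^5$ labels per square, and the set of possible labels does not depend on the table.

A \emph{colouring} assigns a colour to every label. Given a colouring, the \emph{vote} of a regular stretch is the majority colour among the labels of its junctions, with ties counted as $0$.

\begin{theorem}\label{thm_colour}
For every table of the form \eqref{eq_table} and every almost invariant set, there is a colouring with the following properties.
\begin{enumerate}[(i)]
\item The chords $z_0$ that have a regular forward or backward stretch whose vote differs from $u(z_0)$ form a set of measure at most $\delta^8$.
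\item If a label has colour $\e$, then $\{u=\e\}$ has area at least $K^{-C}w^2$ within distance $K^Cw$ of the square of that label.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $v$ be the average of $u$ over discs of radius $\sigma'/C_1$. It has Lipschitz constant at most $C/\sigma'$. By \eqref{eq_osc} and \eqref{eq_ai}, the integral of $|u-v|$ over $\{\sin\theta\ge\lambda^{-17}/2\}$ is at most $K^C\delta^{10}$.

Let $\cB$ be the set of $z_0$ for which there is a multiple $j$ of $n/2$, with $|j|\le N$, such that either $u(z_j)\ne u(z_0)$, or $\sin\theta_j\ge\lambda^{-17}/2$ and $|u-v|(z_j)>1/10$. Then $\mu(\cB)\le\delta^9$.

We say that a regular piece has colour $\e$ if $|v-\e|\le1/10$ at its middle collision. By Lemma \ref{lem_tube}, $|v-\e|\le1/5$ at the middle collision of every nearby segment provided by that lemma.

Put $w'=K^6w$. For a label $\lab$ and a colour $\e$, consider the pieces of colour $\e$ that leave a junction with label $\lab$. Choose a maximal $w'$-separated family $\mathcal N^+(\lab,\e)$ of them, and let $W^+(\lab,\e)$ be the sum of $J$ over this family. Define $\mathcal N^-$ and $W^-$ in the same way, using the pieces that arrive at such a junction.

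Move the two ends of each piece of $\mathcal N^\pm(\lab,\e)$ by at most $w$. The resulting families of segments are disjoint, and their total measure is at least $cw^2W^\pm(\lab,\e)$. They all pass within $K^Cw$ of the square of $\lab$, so
\begin{equation}\label{eq_W}
W^\pm(\lab,\e)\le K^C .
\end{equation}
Moreover $u=\e$ on these families, outside $\cB$. So $\{u=\e\}$ has measure at least
\begin{equation}\label{eq_mass}
cw^2W^+(\lab,\e)-\delta^9
\end{equation}
within $K^Cw$ of the square.

\medskip
\emph{Step 2.} This step is Hopf's argument. Take $\pi^-\in\mathcal N^-(\lab,0)$ and $\pi^+\in\mathcal N^+(\lab,1)$. By \eqref{eq_schur} and the definition of a label,
\[
|p^-(\pi^-)-p^+(\pi^+)|\ge9/(10K).
\]
Move the two outer ends by at most $w$, and give the two inner ends a common value $s$. When $s$ is in the square of $\lab$, the two values of $\cos\theta$ at $s$ differ by at most $CKw$. The derivative of this difference with respect to $s$ has absolute value at least $1/(2K)$. So the difference vanishes for some $s$ within $CK^2w$ of the square.

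We obtain a family of orbit segments of $2n$ flights, lying within $CK^4w<w'/2$ of $\pi^-$ and $\pi^+$. By \eqref{eq_prod} and \eqref{eq_schur}, its measure is at least $cw^2J(\pi^-)J(\pi^+)/K$. Different pairs give disjoint families. Each of these orbits has $v\le1/5$ at the middle of its first piece and $v\ge4/5$ at the middle of its second, so its central collision lies in $\cB$. Therefore
\begin{equation}\label{eq_hopf}
W^-(\lab,0)\,W^+(\lab,1)\le\delta^6 .
\end{equation}

Let $\kappa=K^{-C_2}$, where $C_2$ is a large constant. Give $\lab$ the colour $\e$ if both $W^+(\lab,\e)$ and $W^-(\lab,\e)$ are at least $\kappa$. By \eqref{eq_hopf}, at most one colour qualifies. If neither does, give $\lab$ the majority value of $u$ on its square. Property (ii) follows from \eqref{eq_mass}.

\medskip
\emph{Step 3.} Suppose that $z_0\notin\cB$, that $u(z_0)=\e$, and that one of its regular stretches has the wrong vote. All the pieces of this stretch have colour $\e$. At least $R/4$ of its junctions have $W^+(\lab,\e)<\kappa$, or at least $R/4$ have $W^-(\lab,\e)<\kappa$. The two cases are symmetric, and we treat the first.

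The pieces leaving the junctions lie within $w'$ of some $\pi_i\in\mathcal N^+(\lab_i,\e)$, $i=1,\dots,R$. All the regular segments that follow a given sequence $(\pi_i)$ lie within $2w'$ of any one of them. By Lemma \ref{lem_tube} and \eqref{eq_prod}, their measure is at most
\[
(w')^2(CK)^R\prod_{i=1}^RJ(\pi_i).
\]
There are at most $K^Cw^{-2}$ choices of $\lab_1$, and at most $K^C$ choices of $\lab_{i+1}$ once $\pi_i$ is known. Sum over the sequences, using \eqref{eq_W}, and over the set of junctions at which $W^+<\kappa$. The total is at most $K^{CR}\kappa^{R/4}$, with $C$ independent of $C_2$. For large $C_2$ this is at most $K^{-R}\le\delta^{10}$. Adding up over the $40R$ stretches proves (i).
\end{proof}

\section{Nonexistence of Almost Invariant Sets}\label{sec_sets}

This section contains the central step of the proof.

\begin{theorem}\label{thm_sets}
With high probability, every almost invariant set $A$ of the random table satisfies $\min(\mu(A),1-\mu(A))=o(1)$, uniformly in $A$.
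\end{theorem}

\subsection{Shifting the Future Against the Past}

Fix $i\in\{0,1\}$ and a level $t$. We look at the collision $z_i$, and call $(s_i,\g(s_i))$ its \emph{base point}.

A \emph{backward test} assigns to every table and every $s$ a set $A^-_s$ of flights arriving at the base point $(s,\g(s))$. To each of these flights it also assigns at most $K$ boundary points, its \emph{witnesses}, all at distance more than $C_0t$ from $s$. We impose the following locality condition. Suppose a second table has the same base point, and the same vectors in all the cells that contain a witness of the flight. Then the flight belongs to $A^-_s$ for the second table too, with the same witnesses.

A \emph{forward test} $A^+_s$ is defined in the same way, with flights leaving the base point. For a given table, the angle $\theta_i$ identifies $A^\pm_s$ with subsets of $(0,\pi)$. We write $|\cdot|$ for Lebesgue measure.

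\begin{lemma}\label{lem_shift}
Let $\tau>0$ and $B\ge1$, and let $\nu$ be a probability measure on $[-K^{-21}t,K^{-21}t]$. Fix a family of at most $e^B$ pairs of tests. With probability at least $1-e^{-B}-\sigma$, every pair in the family satisfies
\begin{multline*}
(ds\times\nu)\big\{(s,\alpha):|A^-_s\cap(A^+_s-\alpha)|>2\tau\big\}\\
\le C\,\big|\{s:|A^-_s\cap A^+_s|>\tau\}\big|+CKBt .
\end{multline*}
\end{lemma}

\begin{proof}
Choose at random one of the four residue classes of $\psi_I/t$ modulo $4$. Keep each cell of level $t$ in that class independently, with probability $1/(32K)$. This gives a random family $\cJ$ of disjoint cells, independent of the table. Let $\hat A^\pm_s\subset A^\pm_s$ consist of the flights that have no witness in a cell of $\cJ$.

For $I\in\cJ$, let $Y_I$ be the measure of the set of $s$ in the arc of $I$ with $|\hat A^-_s\cap\hat A^+_s|>\tau$. Let $X_I$ be the $ds\times\nu$ measure of the set of $(s,\alpha)$, with $s$ in the core of $I$, such that $|\hat A^-_s\cap(\hat A^+_s-\alpha)|>\tau$. Put $X_I=0$ if $\xi_I$ is not moderate.

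Condition on $\cJ$ and on the vectors outside $\cJ$. By locality, $(X_I,Y_I)$ depends only on $\xi_I$, so these pairs are independent. A tilt at $s$ leaves the sets of flights $\hat A^\pm_s$ unchanged. The tilt by $\alpha$, or by $\alpha/2$ if $\ell=0$, shifts the correspondence between incoming and outgoing flights by $\alpha$. So Lemma \ref{lem_tilt} gives $\E X_I\le C_3\E Y_I$ for a constant $C_3$.

Since $0\le X_I,Y_I\le C_0t$, the inequality $e^x\le1+x+x^2$ for $|x|\le1$ yields
\[
\E\exp\big(c(X_I-2C_3Y_I)/t\big)\le1
\]
for a small constant $c$. Multiply over $I$, and use Jensen's inequality for the average $\E_\cJ$ over $\cJ$. By Markov's inequality, outside a set of tables of probability $e^{-B}$, all the pairs of tests satisfy
\[
\E_\cJ\sum_{I\in\cJ}X_I\le2C_3\,\E_\cJ\sum_{I\in\cJ}Y_I+2Bt/c .
\]
The average on the right is at most $CK^{-1}|\{s:|A^-_s\cap A^+_s|>\tau\}|$.

To bound the left side from below, assume $\Omega$ and suppose that $|A^-_s\cap(A^+_s-\alpha)|>2\tau$. The cell whose core contains $s$ belongs to $\cJ$ with probability $1/(128K)$. Given this, each element of the intersection is lost with probability at most $1/4$, because its witnesses lie in at most $8K$ other cells. So at least half of the intersection survives, with probability at least $1/2$. The lemma follows.
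\end{proof}

\subsection{Proof of Theorem \ref{thm_sets}}

Let $t_1,t_2,t_3$ be the levels nearest to $\delta^{7/3}$, $\delta^{1.9}$ and $\delta^{1.8}$, and put $\alpha_j=K^{-21}t_j$. We argue for $i=0$ and for $i=1$, in the coordinates $(s,\theta)=(s_i,\theta_i)$. We use finitely many of the sets $\A_k$ and finitely many events of high probability, none of which depends on $A$.

\medskip
\emph{Step 1: exceptional sets.} Let $E^+_t$ be the set of chords with $|s_j-s_i|\le C_0t$ for some $j\in(i,N]$. Define $E^-_t$ likewise, with $j\in[-N,i)$. Apply Theorem \ref{thm_rec} with $L=K$ and $d_*=\delta^3$, Lemma \ref{lem_regular}, and Markov's inequality. With high probability $\Omega$ holds, and inside $\A_k$:
\begin{enumerate}[(a)]
\item $|E^\pm_t|\le\delta^{-o(1)}t$ for the finitely many values of $t$ used below;
\item the chords with $|s_j-s_i|\le K^Ct_3$ for two different indices $j\ne i$ in $[-N,N]$ have area at most $\delta^3$;
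\item outside a set of area $\delta^{2-o(1)}$, every chord has a regular forward stretch and a regular backward stretch.
\end{enumerate}
The \emph{forward and backward votes} of a chord are those of its nearest regular stretches. A colouring is \emph{correct on $\A_k$} if both votes exist and equal $u$ on $\A_k$, outside a set of area $\delta^{2-o(1)}$. By (c), the colouring of Theorem \ref{thm_colour} is correct on each $\A_k$.

\medskip
\emph{Step 2: the basic estimate.} Two chords $\theta$ and $\theta+\alpha$ of the same pencil form a \emph{split pair} if $u$ takes different values on them.

Fix a colouring and a colour $\e$. Let $A^-_s$ consist of the flights outside $E^-_t$ with $z_{-n}\in\A_{k+1}$ and backward vote $\e$. Let $A^+_s$ consist of the flights outside $E^+_t$ with $z_n\in\A_{k+1}$ and forward vote $1-\e$. These are tests, and their witnesses are the collisions in $[-N,i)$ and $(i,N]$ respectively. If the colouring is correct on $\A_{k+2}$, then $\int|A^-_s\cap A^+_s|\,ds\le\delta^{2-o(1)}$.

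Fix in advance a family of at most $e^B$ colourings, and suppose that one of them is correct on $\A_{k+2}$. By Lemma \ref{lem_shift}, outside a set of $(s,\alpha)$ of $ds\times\nu$ measure $\delta^{-o(1)}(\delta^2/\tau+Bt)$,
\begin{equation}\label{eq_basic}
\big|\{\theta:\ \theta,\theta+\alpha\text{ form a split pair in }\A_k,\ \ \theta\notin E^-_t,\ \ \theta+\alpha\notin E^+_t\}\big|\le6\tau .
\end{equation}

\medskip
\emph{Step 3: a small family of colourings.} First use the family of all colourings, for which $B=\delta^{-2-o(1)}$. Take $t=t_1$, $\tau=\delta^{5/3}$, and $\nu$ uniform on $[-\alpha_1,\alpha_1]$. Combine \eqref{eq_basic} with (a). Outside a set of pencils of measure $\delta^{1/3-o(1)}$, the split pairs in $\A_k$ have measure $O(\tau)$ for nine tenths of the shifts.

Every shift of size at most $\alpha_1/2$ is a sum of two of these good shifts. So any $|\alpha|\le K^C\delta$ is a sum of at most $K^C\delta/\alpha_1$ of them. Since $\tau\delta/t_1$ is of order $\delta^{1/3}$, we obtain
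\begin{equation}\label{eq_first}
\int_{\A_{k-1}}|u\circ R^i_\alpha-u|\,dz\le\delta^{1/3-o(1)}\qquad\text{for all }|\alpha|\le K^C\delta .
\end{equation}

Call a square \emph{mixed} if each colour has area at least $K^{-C}w^2$ within $K^Cw$ of it, with $C$ larger than in Theorem \ref{thm_colour}(ii). By \eqref{eq_osc} and \eqref{eq_first}, at most $\delta^{-5/3-o(1)}$ mixed squares meet $\A_7$. In a square that is not mixed, every label has the majority colour of the square, and the neighbouring squares have the same majority colour.

Change the colour of a label to $0$ if its square misses $\A_7$. The colouring remains correct on $\A_6$. The rows of the grid now split into at most $\delta^{-1.69}$ runs in total, each of which is a single square or has a single colour. The colourings of this kind form a fixed family, for which we can take $B=\delta^{-1.7}$.

\medskip
\emph{Step 4: pairs that return.} From now on we use this smaller family, with $\tau=\delta^{1.95}$. Both $\delta^2/\tau$ and $Bt_3$ are bounded by a positive power of $\delta$. By \emph{most pencils} we mean all but a set of $s$ of measure $o(1)$. All pairs will have the form $\theta,\theta+\alpha_2$.

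Apply \eqref{eq_basic} with $k=4$, $t=t_2$, and $\nu$ uniform on $\{\pm\alpha_2\}$. On most pencils, apart from pairs of measure $O(\tau)$:
\begin{equation}\label{eq_dich}
\begin{gathered}
\text{if one member of a split pair in $\A_4$ is outside $E^-_{t_2}$,}\\
\text{then the other member is in $E^+_{t_2}$.}
\end{gathered}
\end{equation}
This is not yet enough, because $E^\pm_{t_2}$ is large enough to contain the whole boundary of $A$. We exclude that possibility with the coarser level $t_3$.

Let $A^-_s$ consist of those $\theta$ for which $\theta$ and $\theta+\alpha_2$ are both outside $E^-_{t_3}$, both have $z_{-n}\in\A_3$, and have different backward votes. This is a backward test at level $t_3$.

To define a forward test, let the \emph{gap} of a chord be the distance from $\g(s)$ to its line. Let the gap of a side flight be the distance from $s$ to its end. Take a flight leaving the base point, of length in $[1/K,K]$, and follow its orbit up to $z_N$. Stop at the first flight, other than an initial chord, whose gap is at most $C_0t_3$. Put the initial flight in $A^+_s$ if there is no such flight, or if its gap exceeds $C_0t_2$. This is a test at level $t_3$, whose witnesses are the collisions after $z_i$ and before the stop. It has two properties.
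\begin{itemize}
\item By \eqref{eq_line}, a chord of $\A_5$ outside $A^+_s$ lies in $E^+_{K^Ct_2}$. By (a), such chords have measure at most $\delta^{1.89}$ on most pencils.
\item A chord of $\A_5$ in $A^+_s\cap E^+_{t_2}$ returns twice to within $K^Ct_3$ of $s$, once at the stop and once later. By (b), such chords have measure at most $\tau$ on most pencils.
\end{itemize}

By \eqref{eq_dich}, on most pencils $A^-_s$ is contained in $E^+_{t_2}$ up to measure $O(\tau)$. The second property then gives $|A^-_s\cap A^+_s|\le C\tau$. Apply Lemma \ref{lem_shift} at level $t_3$, with $\nu$ uniform on $[-\alpha_3,\alpha_3]$. On most pencils we get $|A^-_s\cap(A^+_s-\alpha)|\le C\tau$ for three quarters of the shifts $\alpha$.

By the first property, the $\nu$-average of $|A^-_s\setminus(A^+_s-\alpha)|$ is at most $|A^-_s|\,\delta^{1.89}/\alpha_3=o(|A^-_s|)$. Hence $|A^-_s|\le C\tau$.

So on most pencils, the split pairs in $\A_2$ with both members outside $E^-_{t_3}$ have measure $O(\tau)$. Exchanging past and future gives the same bound for $E^+_{t_3}$. By (b), we may also discard the pairs with a member in $E^-_{t_3}\cap E^+_{t_3}$. Each remaining pair has one member outside $E^-_{t_3}$ and the other outside $E^+_{t_3}$, and these pairs are controlled by \eqref{eq_dich}. We conclude that on most pencils, the set of all split pairs in $\A_2$ has measure $O(\tau)=o(\alpha_2)$.

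\medskip
\emph{Step 5: conclusion.} On such a pencil, the function
\[
\theta\mapsto\frac1{\alpha_2}\int_0^{\alpha_2}u(s,\theta+x)\,dx
\]
has total variation $o(1)$ in $\A_1$. By \eqref{eq_first}, it is $o(1)$-close to $u$ in $L^1(\A_1)$. This holds for both $i=0$ and $i=1$. So in $L^1(ds_0\,ds_1)$, the function $u$ is $o(1)$-close to a function of $s_0$, and also to a function of $s_1$. It is therefore $o(1)$-close to a constant. Since $u$ takes only the values $0$ and $1$, the theorem follows.\qed

\section{Ergodicity}\label{sec_erg}

We now regard $T$ as a map of the oriented lines that meet the interior of $\G$. For a bounded continuous function $F$ on the space of oriented lines, put
\[
V_m(\G,F,q)=\int\bigg|\frac1m\sum_{j=0}^{m-1}F\circ T^{qj}-\int F\,d\mu\bigg|^2d\mu .
\]

\begin{theorem}\label{thm_equi}
Let $m=\lceil\delta^{-30}\rceil$. For the random table \eqref{eq_table}, $\E V_m(\G,F,q)\to0$ as $\delta\to0$.
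\end{theorem}

\begin{proof}
Let $\LL$ be the set of lines meeting a large disc, with its usual measure. Extend $f=T^q$ to $\LL$ by the identity. The set of lines meeting $\G$ differs by measure $o(1)$ from the set $\LL_0$ of lines meeting the unperturbed table. Let $\Phi$ equal $F$ minus its mean on $\LL_0$, and let $\Phi=0$ elsewhere. It suffices to show that $m^{-1}\sum_{j<m}\Phi\circ f^j$ tends to $0$ in mean square.

\medskip
\emph{Step 1: a Markov chain.} Condition on the vectors of all levels above $\sigma$. Consider the Markov chain on $\LL$ that applies $f$ with a fresh sample of the vectors of level $\sigma$ at each step. Its transition operator $P$ preserves the measure on $\LL$.

Given the incoming line, a step of $f$ is determined by the vectors of the cells that contain its collisions. So the chain and the true orbit have the same law on the event that the collisions of the first $m$ steps are $C_0\sigma$-separated.

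For the true orbit, this event has probability $1-o(1)$. To see this, apply Theorem \ref{thm_rec} with $L=\delta^{-31}$ and $d_*=\sigma$. Some collision is inadmissible with probability at most $CmL^{-2}+\sigma$. A coincidence on an admissible segment has probability at most $Cm^2\exp(C\lambda^{7/2})\,\sigma$, and $\sigma\le Ce^{-\lambda^4}$.

For the chain, the mean square of the time average of $\Phi$ equals $\langle\Phi,g\rangle$, where
\[
g=\frac1m\Phi+\sum_{j=1}^{m-1}\frac{2(m-j)}{m^2}P^j\Phi .
\]
Since $\Phi$ has mean zero, it is enough to show that, with high probability, $g$ is $o(1)$-close to a constant in $L^1(\LL_0)$.

\medskip
\emph{Step 2: the level sets of $g$.} We have $\|g\|_\infty\le C$ and $\|g-Pg\|_\infty\le C/m$. Hence
\[
\E\|g\circ f-g\|_2^2=2\,\E\langle g,g-Pg\rangle\le C/m,
\]
and so $\E\|g\circ f-g\|_1\le C\delta^{15}$.

Let $z$ be a chord with $\sin\theta\ge\lambda^{-18}$, and let $|\alpha|\le\sigma'$. Tilt at level $\sigma$ at the initial point of $z$, keeping the incoming flight, so that $z$ is replaced by the line $R^0_\alpha z$. The function $g$ does not change. The line $f^{-1}z$ does not change either, unless another collision of that step lies in the tilted arc. By Theorem \ref{thm_rec}, this has probability less than $\delta^{15}$. So Lemma \ref{lem_tilt} gives
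\[
\E\int_{\sin\theta\ge\lambda^{-18}}|g(R^0_\alpha z)-g(f^{-1}z)|\,d\mu\le C\delta^{15}.
\]
The same bound therefore holds with $g(z)$ in place of $g(f^{-1}z)$. Reversing time, we obtain it for $R^1_\alpha$ as well.

By Markov's inequality, with high probability $\|g\circ f-g\|_1\le\delta^{14}$, and the left sides of \eqref{eq_ai} are at most $\delta^{14}$ when $u$ is replaced by $g$. Now use the identity
\[
|g(z)-g(z')|=\int_\R\big|1_{\{g>x\}}(z)-1_{\{g>x\}}(z')\big|\,dx .
\]
It shows that $\{g>x\}$ is almost invariant for all $x$ outside a set of measure $O(\delta^4)$. By Theorem \ref{thm_sets}, each of these sets has $\mu$-measure $o(1)$ or $1-o(1)$. Hence $g$ is $o(1)$-close to its median in $L^1(\mu)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_a} and Corollary \ref{cor_b}]
Fix $\ell\ge0$. By dominated convergence, $V_m(\G,F,q)$ is continuous in $\G\in\K$. So the set
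\[
\mathcal U(F,q,k)=\{\G\in\K:V_m(\G,F,q)<1/k\text{ for some }m\}
\]
is open. By \eqref{eq_size} and Theorem \ref{thm_equi}, its closure contains every $C^\infty$ table, so it is dense.

Intersect these sets over all $q,k\ge1$, and over a countable dense family of compactly supported continuous functions $F$. The intersection is a dense $G_\delta$. The variance of the projection of $F$ onto the $T^q$-invariant functions is at most $V_m(\G,F,q)$, for every $m$. For a table in the intersection, this projection is therefore constant for a family of $F$ that is dense in $L^2(\mu)$. Hence $T^q$ is ergodic. Corollary \ref{cor_b} is the case $\ell=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_c}]
Up to a null set, the geodesic flow on $\C(\G,\ell)$ is a suspension of $T^2$. So it is ergodic exactly when $T^2$ is. Intersect the sets given by Theorem \ref{thm_a} over all rational $\ell>0$. For a fixed table, $V_m$ is continuous in $\ell$. By the mean ergodic theorem, the heights for which $T^2$ is ergodic therefore form a $G_\delta$ set.
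\end{proof}

\appendix
\section{Random Tridiagonal Matrices}

The proof of Lemma \ref{lem_regular} relies on two estimates from the theory of random operators. The first is Wegner's \cite{wegner}; see also \cite{aw}. The second is a version of the argument of Kunz and Souillard \cite{ks}. We include its proof because we need an explicit rate that is uniform in the off-diagonal entries.

\begin{lemma}\label{lem_jacobi}
Let $B,M,Y\ge1$. Let $\cH$ be a real symmetric tridiagonal $m\times m$ matrix with fixed off-diagonal entries $0<|\beta_j|\le B$. Suppose its diagonal entries $a_j$ are independent, with densities at most $M$. Then $G=\cH^{-1}$ satisfies, with absolute constants,
\[
\PP(\|G\|>Y)\le\frac{CMm}{Y},\qquad\E\big[\,|G(1,m)|;\ \|G\|\le Y\big]\le C\sqrt{MY}\,e^{-cm/(BM)^2}.
\]
\end{lemma}

\begin{proof}
Wegner's estimate says that the expected number of eigenvalues in an interval is at most $CMm$ times its length. This gives the first inequality.

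For the second, put $\beta_m=1$, $x_1=0$ and $x_{j+1}=-\beta_j^2/(a_j+x_j)$. Gaussian elimination gives
\[
|G(1,m)|=\prod_{j=1}^m\frac{|\beta_j|}{|a_j+x_j|},\qquad|x_{m+1}|=|G(m,m)| .
\]
On $L^2(\R)$, define contractions $Q_j$ and unitary operators $U_j$ by
\[
Q_jf(x)=\E f(x+a_j),\qquad U_jf(x)=|\beta_j/x|\,f(-\beta_j^2/x).
\]
The expectation in the lemma is at most $(Q_1U_1\cdots Q_mU_m1_{[-Y,Y]})(0)$, and $|Q_1f(0)|\le\sqrt M\,\|f\|$. So it suffices to prove that $\|Q_jU_jQ_{j+1}\|^2\le1-\eta$, where $\eta=c/(BM)^2$.

Suppose this fails for a unit vector $f$, and put $g=Q_{j+1}f$. If $a,a'$ are independent copies of $a_{j+1}$, then
\[
\tfrac12\,\E\|f(\cdot+a-a')-f\|^2=\|f\|^2-\|g\|^2\le\eta .
\]
Also $|a-a'|\ge1/(4M)$ with probability at least $1/2$. So some translation by at least $1/(4M)$ moves $f$, and hence $g$, by at most $2\sqrt\eta$. Using at most $CBM$ copies of this translation, we find ten disjoint translates of $[-B,B]$. If $c$ is small, the norm of $g$ on each of them is within $1/100$ of its norm on $[-B,B]$. So $g$ has norm at most $2/5$ on $[-B,B]$.

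The same argument, with $Q_j$ in place of $Q_{j+1}$, applies to $U_jg$. Since $|\beta_j|\le B$, this shows that $g$ has norm at most $2/5$ outside $[-B,B]$ as well. That contradicts $\|g\|^2\ge1-\eta$.
\end{proof}

\end{document}
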